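\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\theoremstyle{plain}\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}\newcommand{\Z}{{\mathbb Z}}\newcommand{\T}{{\mathbb T}}
\newcommand{\Bc}{{\mathcal B}}\newcommand{\Sc}{{\mathcal S}}
\newcommand{\Dc}{{\mathcal D}}\newcommand{\Rc}{{\mathcal R}}
\newcommand{\Ic}{{\mathcal I}}\newcommand{\Ec}{{\mathcal E}}
\def\im{{\rm i}}\def\e{{\rm e}}\def\di{{\rm d}}
\def\sleq{\preceq}
\def\norma#1{\left\|#1\right\|}
\def\med#1{\left\langle#1\right\rangle}
\def\lw#1{[\![#1]\!]}
\numberwithin{equation}{section}

\begin{document}
\title{Asymptotic stability of breathers in the chain of coupled rotators}
\author{Claude}
\date{Autonomous unpublished manuscript}
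\maketitle

\begin{abstract}
We study the infinite Hamiltonian chain of rotators with interaction $1-\cos$, or more generally with a generic even periodic interaction having a soft minimum. We prove that every solution in which one rotator is fast and the rest of the chain has small energy converges, as $t\to\pm\infty$, to a periodic, exponentially localized solution (rotobreather). We also determine which rotobreathers are Lyapunov stable in energy space. Asymptotic stability of breathers in chains was known for potentials whose anharmonic part vanishes to order 8. Here the anharmonic part is quartic, so that its effect on the radiation is not perturbative, and no spatial decay of the data is assumed beyond finite energy. The main tool is a monotone functional built from two approximate conservation laws.
\end{abstract}

\section{Introduction}

The object of this paper is the chain of rotators with Hamiltonian
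\begin{equation}\label{H}
H:=\sum_{n\in\Z}\left[\frac{p_n^2}{2}+W(q_{n+1}-q_n)\right],\qquad q_n\in\T:=\R/2\pi\Z\ ,
\end{equation}
the standard case being $W(r)=1-\cos r$. It has periodic solutions in which one rotator turns fast, while the others oscillate with an amplitude decreasing exponentially with the distance. These are the counterpart for rotators of the breathers of MacKay and Aubry \cite{MA94}, and are called rotobreathers (see \cite{TP96,FW98,FMF03}). By scaling, fast rotation is the same as weak coupling.

The basic question is whether the energy of a perturbed breather stays localized forever. Perturbation theory gives exponentially long times, both for rotators \cite{BG93} and for oscillators \cite{Bam96}. Bambusi \cite{Bam13} reached infinite times, and proved asymptotic stability in energy space, for harmonically coupled oscillators whose anharmonic potential is $O(q^8)$. Similar degeneracy assumptions appear in the results on the discrete nonlinear Schr\"odinger equation \cite{CT09,KPS09,MP12,MY21}. The reason is that linear waves on a chain decay only like $t^{-1/3}$, and all these proofs treat the nonlinearity as a perturbation of the linear flow. The standard models have quartic terms, for which this is impossible. Solitary waves of the FPU chain avoid the difficulty by outrunning the radiation \cite{Miz09}, but a breather does not move.

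Here we prove asymptotic stability for \eqref{H}, when $W$ is even and $W''''(0)<0<W''(0)$. More precisely, if one rotator is fast and the two remaining half chains have small energy, then, whatever the angles between these three parts, the solution converges to a rotobreather in $\ell^s$ for every $s>2$. For $W=1-\cos$ there are two families of such rotobreathers. The one in which the half chains are in phase is unstable; the one in which they are in antiphase is Lyapunov stable in $\ell^2$. To our knowledge this is the first asymptotic stability theorem for breathers in a nonintegrable chain with a nonvanishing cubic force.

\vskip10pt
The proof has two steps. In the first we construct the rotobreathers together with adapted coordinates. In these coordinates the fast rotator acts as a weak spring between the half chains, up to a localized error which vanishes with the radiation. The decoupling caused by a fast rotator is well known \cite{BG93,FMF03,CEW17}; we need a version with no source term left.

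The second step shows that a soft half chain carries away the energy supplied at its end. We follow the strategy of Ifrim and Tataru \cite{IT23,IT24} for one dimensional cubic defocusing equations. Quadratic densities are corrected so as to satisfy approximate conservation laws, and are then inserted in an interaction Morawetz functional \cite{CGT09,PV09}. Two features of the chain are not covered by that theory. The first is the presence of Umklapp resonances, which we handle by division of symbols. The second is that the dispersion degenerates for long waves, where small $\ell^2$ data correspond to arbitrarily large solutions of the real modified KdV equation. We choose the two densities so that in this limit the derivative of the functional is an exact sum of squares, see \eqref{sos}. (A different pairing of conservation laws for equations of KdV type is used in \cite{Tao07}.) Local decay then follows from a virial argument, in which we use a conjugation from \cite{KMM17}.

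The method needs a nonlinearity which is defocusing at all wave numbers. It therefore does not apply to the pinned chain of \cite{Bam13} with a quartic potential, whose dispersion relation changes convexity. We also do not describe the asymptotic profile of the radiation.

Sect.~\ref{state} contains the statement, Sect.~\ref{pert} the first step, and Sect.~\ref{de} the second step and the proof of the main theorem. Appendix \ref{appA} contains the lemmas on symbols, and Appendix \ref{appB} the computation of the interaction term.

\section{Statement of the main result}\label{state}

We assume:
\begin{itemize}
\item[(H1)] $W\in C^\infty(\T)$ is even, $W(0)=0$, $W''(0)=1$ and $W''''(0)<0$;
\item[(H2)] the function $U(\varphi):=\frac1{2\pi}\int_\T W(\alpha)W(\varphi-\alpha)\di\alpha$ has only nondegenerate critical points.
\end{itemize}
Apart from the normalizations, (H1) is an open condition among even potentials, and (H2) is generic. Both hold for $W=1-\cos$, for which $U=1+\frac12\cos\varphi$.

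With $r_n:=q_{n+1}-q_n$, the equations of motion are
\begin{equation}\label{eq}
\dot r_n=p_{n+1}-p_n\ ,\qquad \dot p_n=W'(r_n)-W'(r_{n-1})\ .
\end{equation}
We write a phase point as $\zeta=(r_{-1},r_0,p_0,\xi)\in\T^2\times\R\times\ell^2$, where $\xi$ collects the $p_n$ with $n\ne0$ and the $r_n$ with $n\ne-1,0$. The vector field is globally Lipschitz, so the flow is global. We put
$$
\norma\xi_s:=\norma\xi_{\ell^s}\ ,\qquad\norma\xi:=\norma\xi_2\ ,\qquad
\norma\xi_\pm:=\norma{(1+|n|)^{\pm6}\xi_n}\ .
$$
The distances $\di_s$ and $\di_-$ are obtained by adding $\norma{\xi-\xi'}_s$, respectively $\norma{\xi-\xi'}_-$, to the distance in $\T^2\times\R$. The notation $a\sleq b$, or $a=O(b)$, means $|a|\le Cb$ with $C$ depending only on $W$.

\begin{theorem}\label{main}
Assume {\rm(H1), (H2)}. There exist $\omega_*,\mu_*>0$ and, for every critical point $\varphi_*$ of $U$ and every $\omega>\omega_*$, a solution of \eqref{eq} of period $2\pi/\omega$, with trajectory $\gamma(\varphi_*,\omega)$, such that the following holds.
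\begin{itemize}
\item[i)] On $\gamma(\varphi_*,\omega)$ one has $p_0=\omega+O(\omega^{-1})$, $r_{-1}+r_0=\varphi_*+O(\omega^{-1})$ and $\xi_n=O(\omega^{-1}\e^{-|n|})$.
\item[ii)] Let $\zeta(t)$ be any solution with $\bar p:=p_0(0)\ge2\omega_*$ and $\norma{\xi(0)}\le\mu_*$. Then there exist a smooth function $\omega(t)$ and critical points $\varphi_\pm$ of $U$ such that
\begin{itemize}
\item[ii.1)] $|p_0(t)-\bar p|+|\omega(t)-\bar p|\sleq1/\bar p$ and $\norma{\xi(t)}\sleq\norma{\xi(0)}+1/\bar p$ for all $t\in\R$;
\item[ii.2)] as functions of $t$,
$$
\di_-\big(\zeta(t),\gamma(\varphi_\pm,\omega(t))\big)\in L^2(\R_\pm),\quad
\di_{10}\big(\zeta(t),\gamma(\varphi_\pm,\omega(t))\big)\in L^{10}(\R_\pm);
$$
\item[ii.3)] the limits $\omega_\pm:=\lim_{t\to\pm\infty}\omega(t)$ exist, and for $2<s\le\infty$
$$
\lim_{t\to\pm\infty}\di_s\big(\zeta(t),\gamma(\varphi_\pm,\omega_\pm)\big)=0\ .
$$
\end{itemize}
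\item[iii)] Let $\omega\ge3\omega_*$ and $\gamma:=\gamma(\varphi_*,\omega)$. If $\varphi_*$ is a local minimum of $U$ and $\mu:=\di_2(\zeta(0),\gamma)$ is small enough (depending on $\omega$), then $\varphi_\pm=\varphi_*$ and
$$
\sup_{t\in\R}\di_2(\zeta(t),\gamma)\sleq\omega\mu\ .
$$
If $\varphi_*$ is a local maximum, then $\gamma$ is Lyapunov unstable.
\end{itemize}
\end{theorem}

\begin{remark}
For the interaction $\epsilon W$, rescaling turns the assumptions of ii) into $p_0\ge2\omega_*\sqrt\epsilon$ and $\sum_{n\ne0}p_n^2+\epsilon\sum_{n\ne-1,0}r_n^2\le\mu_*^2\epsilon$. So at weak coupling the theorem applies to a rotator with speed of order one, and no nonresonance condition is needed.
\end{remark}

\section{Construction of the breathers and coordinates close to them}\label{pert}

\subsection{Statement}

Let $X_0(\xi)$ be the vector field of the two half chains with free ends, obtained from \eqref{eq} by deleting $W'(r_0)$ and $W'(r_{-1})$. Let $H_0(\xi)$ be their energy, and $e_{\pm1}$ the unit vectors in the directions $p_{\pm1}$.

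\begin{theorem}\label{coord}
For $\omega_*$ large there exist a smooth map $b(\alpha,\varphi,\omega)$ from $\T^2\times(\omega_*,\infty)$ to the phase space and a smooth function $\tau(\varphi,\omega)$ with the following properties.
\begin{itemize}
\item[i)] The components of index $n$ of $b-(\alpha,\varphi-\alpha,\omega,0)$, and their first derivatives, are $O(\omega^{-1}\e^{-|n|})$. Every phase point with $p_0>\omega_*+1$ can be written uniquely as
$$
\zeta=b(\alpha,\varphi,\omega)+(0,0,0,\eta)\ ,\qquad\eta=(\tilde p,\tilde r)\in\ell^2\ .
$$
\item[ii)] $\tau=\omega^{-2}U'(\varphi)\big(1+O(\omega^{-2})\big)$, and the first derivatives of $\tau$ are $O(\omega^{-2})$.
\item[iii)] In these coordinates \eqref{eq} takes the form
\begin{gather}
\dot\eta=X_0(\eta)-\tau(e_1-e_{-1})+f\ ,\qquad\norma f_+\sleq\omega^{-1}\norma\eta_-\ ,\label{eta}\\
\dot\varphi=\tilde p_1-\tilde p_{-1}+O(\omega^{-1}\norma\eta_-)\ ,\qquad|\dot\alpha-\omega|+|\dot\omega|\sleq\norma\eta_-\ .\label{phi}
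\end{gather}
\end{itemize}
\end{theorem}

\begin{remark}\label{exist}
If $U'(\varphi_*)=0$, then $\eta=0$, $\varphi=\varphi_*$, $\alpha=\omega t$ is a solution. Its trajectory is our $\gamma(\varphi_*,\omega)$, and item i) of Theorem \ref{main} follows.
\end{remark}

\subsection{Proof of Theorem \ref{coord}}

For every $(\varphi,\omega)$ we construct a periodic motion of the chain subject to suitable constant torques. Let $\med\cdot$ be the mean over $\alpha\in\T$, let $\Pi y:=y-\med y$, and let $\partial_\alpha^{-1}$ be the primitive with zero mean. For small $y\in C^0(\T)$ the equation $\med{W'(c+y)}=0$ defines a smooth function $c(y)$ with $c(0)=0$. Given functions $y_n$ of zero mean, put
$$
r_{-1}=\alpha+y_{-1}\ ,\qquad r_0=\varphi-\alpha+y_0\ ,\qquad r_n=c(y_n)+y_n\quad(n\ne-1,0)\ ,
$$
and consider
$$
y_n=\omega^{-2}\partial_\alpha^{-2}\Pi\big[W'(r_{n+1})-2W'(r_n)+W'(r_{n-1})\big]\ .
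$$
The implicit function theorem, in the norm $\sup_n\e^{|n|}\norma{y_n}_{C^0}$, gives a solution which is smooth in $(\varphi,\omega^{-2})$ and vanishes at $\omega^{-2}=0$. By the equation it is also smooth in $\alpha$. We complete the definition of $b$ by
$$
p_n:=\omega\delta_{n0}+\omega^{-1}\partial_\alpha^{-1}\Pi\big[W'(r_n)-W'(r_{n-1})\big]\ .
$$
The estimates in i) are clear. They show that $(\alpha,\varphi,\omega)\mapsto(r_{-1},r_{-1}+r_0,p_0)$ is $C^1$ close to the identity, which gives the rest of i).

Put $\tau_n:=\med{W'(r_n)}$, which vanishes for $n\ne-1,0$. By construction
$$
\omega\partial_\alpha r_n=p_{n+1}-p_n\ ,\qquad\omega\partial_\alpha p_n=W'(r_n)-W'(r_{n-1})-(\tau_n-\tau_{n-1})\ .
$$
Hence $\omega\partial_\alpha H(b)=-\sum p_n(\tau_n-\tau_{n-1})$. Taking the mean we get $\tau_0=\tau_{-1}=:\tau$. So, if $\mathcal X$ is the vector field \eqref{eq},
\begin{equation}\label{inv}
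\omega\partial_\alpha b=\mathcal X(b)+\tau(e_1-e_{-1})\ .
\end{equation}
The function $\omega^2\tau$ is smooth in $(\varphi,\omega^{-2})$. Integrating twice by parts, its value at $\omega^{-2}=0$ is
$$
\lim_{\omega\to\infty}\med{W''(\varphi-\alpha)\,\omega^2y_0}=\med{W(\varphi-\alpha)\big[W'(\alpha)-2W'(\varphi-\alpha)\big]}=U'(\varphi)\ .
$$
By (H2) we can reparametrize $\varphi$, by a diffeomorphism which is smooth in $\omega^{-2}$ and equal to the identity at $\omega^{-2}=0$, so that the zeros of $\tau(\cdot,\omega)$ are exactly those of $U'$. This gives ii) and preserves i) and \eqref{inv}.

Finally, by \eqref{inv}, the equations of motion read
$$
\big[(\dot\alpha-\omega)\partial_\alpha+\dot\varphi\partial_\varphi+\dot\omega\partial_\omega\big]b+\dot\eta=\mathcal X(b+\eta)-\mathcal X(b)-\tau(e_1-e_{-1})\ .
$$
The components $r_{-1}$, $r_{-1}+r_0$, $p_0$ of the right hand side are $-\tilde p_{-1}$, $\tilde p_1-\tilde p_{-1}$, $0$. With i), this gives \eqref{phi}. The other components give \eqref{eta}, since $|W'(x+y)-W'(x)-W'(y)|\sleq|x||y|$.\qed

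\section{Dispersive estimates}\label{de}

Consider one half chain $\eta=(p_n,r_n)_{n\ge1}$, subject to a torque at its end and to a localized force:
\begin{equation}\label{half}
\dot\eta=X_0(\eta)-\tau(t)e_1+f(t)\ .
\end{equation}
Here $\tau$ is of class $C^1$ and $f$ is continuous.

\begin{theorem}\label{absorb}
Assume {\rm(H1)}. There exists $\mu_0>0$ with the following property. Let $\eta$ solve \eqref{half} on $[0,T]$, put $m(t):=\norma{\eta(t)}^2+\tau(t)^2$, and assume $M:=\sup_{[0,T]}m\le\mu_0^2$. Then
\begin{align}
\int_0^T\big(\tau^2+\norma\eta_-^2\big)\di t&\sleq m(0)+m(T)+M^2+\int_0^T\big(\dot\tau^2+\norma f_+^2\big)\di t\ ,\label{loc}\\
\int_0^T\norma\eta_{10}^{10}\,\di t&\sleq M^2+M\int_0^T\big(\tau^2+\norma\eta_-^2+\norma f_+^2\big)\di t\ .\label{ten}
\end{align}
\end{theorem}

In the next three subsections we work with the unforced chain on $\Z$, in a small ball of $\ell^2$.

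\subsection{Multilinear forms}

Put $\lambda:=\frac12|W''''(0)|^{1/2}$ and
$$
u_{2n-1}:=\lambda p_n\ ,\qquad u_{2n}:=\lambda\int_0^{r_n}\sqrt{W''}\ ,\qquad g(u_{2n}):=\lambda W'(r_n)\ .
$$
Then $g$ is odd, $g(u)=u-u^3/3+O(u^5)$, and \eqref{eq} becomes $\dot u=X(u)$, with
$$
X_j=g(u_{j+1})-g(u_{j-1})\quad(j\text{ odd}),\qquad X_j=g'(u_j)(u_{j+1}-u_{j-1})\quad(j\text{ even}).
$$
We use the notations
\begin{gather*}
\sigma_j:=(-1)^j,\qquad(\delta u)_j:=u_{j+1}-u_{j-1},\qquad\check u_j:=u_{j+1}+u_{j-1},\\
(\nabla F)_j:=F_j-F_{j-1},\qquad\bar F_j:=\tfrac12(F_j+F_{j-1}),
\end{gather*}
and, for $\theta\in\T^k$,
$$
c_i:=\cos\theta_i,\qquad s_i:=\sin\theta_i,\qquad S:=\sum\theta_i,\qquad\Omega:=2\sum s_i\ .
$$

A \emph{symbol} of degree $k$ is a smooth function $m(\theta)=\sum_{a\in\Z^k}\hat m(a)\e^{\im a\cdot\theta}$ with real $\hat m$. It defines the \emph{plain form} $\sum_a\hat m(a)u_{j+a_1}\cdots u_{j+a_k}$ and, after multiplication by $\sigma_j$, an \emph{alternating form}. By the symbol of a form we always mean the symmetric one.

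The Taylor expansion of $X$ consists of forms with odd symbols. The linear part is $\delta u$. The plain cubic part has symbol $\im\nu$, where
\begin{equation}\label{nu}
\nu:=-\tfrac13\big(s_1+s_2+s_3+\sin S\big)\ .
\end{equation}
The alternating part of $X$ is $\frac12\sigma_j\int_{u_{j-1}}^{u_{j+1}}(g'(u_j)-g'(v))\di v$, so its symbols are $O(|\theta|^3)$ at the origin. This is the reason for the choice of variables.

A \emph{density} is a finite sum of forms of even degree, and a \emph{functional} is the sum over $j$ of a density. A subscript $k$ denotes the part of degree $k$, or its symbol. A functional of degree $k$ is determined by a single symmetric function on
$$
\Gamma_k:=\{\theta\in\T^k:\ S=0\text{ or }S=\pi\}\ ,
$$
namely the plain symbol on $S=0$ and the alternating symbol on $S=\pi$. A density whose sum vanishes identically has the form $\nabla F$, because its symbols are divisible by $1\mp\e^{-\im S}$. The symbols of $\nabla F$ are those of $\bar F$ multiplied by $2\im\tan(S/2)$ in the plain case, and by $2\im\tan((S-\pi)/2)$ in the alternating case.

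We fix a \emph{canonical density} for each functional. Let $\chi$ be an even cutoff supported in $(-1,1)$ and equal to 1 near 0. If the functional has symbol $m$, the plain symbol of the canonical density is $\chi(S)\,m(\theta_1-S/k,\dots,\theta_k-S/k)$, with $S$ taken in $(-\pi,\pi]$. The alternating symbol is given by the same formula with $S-\pi$ in place of $S$.

A dot denotes the derivative along $X$. It exchanges even and odd symbols, and the linear part of $X$ acts as multiplication by $\im\Omega$. Terms of degree at least 12, including Taylor remainders, have $\ell^1$ norm $O(\norma u^2\sum u_j^{10})$. They fit in all the error terms below and will not be mentioned again.

The quantities we want to control in $L^1_t$ are the following. Put
$$
B^l_j:=\check u_ju_{j+l}-u_j\check u_{j+l}\ ,\qquad a_j:=\tfrac13(u_{j-1}^2+u_j^2+u_{j+1}^2)\ ,
$$
and
\begin{gather*}
\Bc:=\sum_{l\ge1}l^{-200}\norma{B^l}^2,\qquad\Sc:=\sum_j\big[a_j^2(\delta^2u)_j^2+a_j(\delta u)_j^4+u_j^{10}\big],\\
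\Dc:=\Bc+\Sc,\qquad\Rc:=\Sc+\sqrt{\Sc\Bc}+\norma u^2\Bc\ .
\end{gather*}
The symbol of $B^l$ is $(c_1-c_2)(\e^{\im l\theta_2}-\e^{\im l\theta_1})$. Thus $\Bc$ measures the overlap of waves with different group velocities, and $\Sc$ measures self interaction.

\begin{definition}
A \emph{block} is one of the following functions, together with a set of variables which it is said to occupy, up to relabelling:
$$
\begin{array}{c|c|c|c|c}
\text{function}&c_1-c_2&s_1s_2\text{ or }s_1^2&s_1&1\\ \hline
\text{occupies}&\theta_1,\theta_2&\theta_1,\theta_2,\theta_3&\theta_1,\dots,\theta_4&\theta_1,\dots,\theta_5
\end{array}
$$
A \emph{generator} of degree $k$ is a product of two blocks occupying disjoint subsets of $\{\theta_1,\dots,\theta_k\}$. It is \emph{slack} if some variable is unoccupied. A symbol on $\T^k$ or on $\Gamma_k$ is \emph{controlled} if it is a combination of generators with smooth coefficients, and \emph{negligible} if slack generators suffice. We use the same words for densities and functionals.
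\end{definition}

Extending the coefficients from $\Gamma_k$ to $\T^k$, one sees that a controlled (negligible) functional has a controlled (negligible) density.

\begin{lemma}\label{bounds}
Let $E$ be a density. If $E$ is controlled, then $\norma E_1\sleq\Dc$. If $E$ is negligible, then $\norma E_1\sleq\norma u\Dc$. If $E$ is controlled and has degree at least 6, then $\norma E_1\sleq\Rc$, and for this it is enough that the coefficients be of class $C^{150}$. Finally, $\Sc(Au)\sleq\Sc(u)$ for every Fourier multiplier $A$ with smooth symbol. The constants depend on the symbols.
\end{lemma}

We call \emph{sonic} the points of $\{0,\pi\}^k$, and \emph{pure} the two points $(0,\dots,0)$ and $(\pi,\dots,\pi)$. For $k=6$, a sonic point is \emph{lopsided} if exactly five entries are equal, and the \emph{diagonal} consists of the permutations of $(\theta,\theta,\theta,-\theta,-\theta,-\theta)$. Odd symbols vanish at all sonic points. By vanishing to order $d$ at $\theta^*$ we mean being $O(|\theta-\theta^*|^d)$.

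\begin{lemma}\label{div}
Let $m$ be a symmetric symbol on $\Gamma_k$.
\begin{itemize}
\item[i)] Let $k=4$. If $m$ is plain and vanishes at all points $(\theta,-\theta,\theta',-\theta')$, in particular if it is plain and odd, then $m=\im\Omega n$ for a symbol $n$. If $m$ is alternating and odd, then $m-\im\Omega n$ is controlled for some even alternating $n$.
\item[ii)] Let $k=6,8,10$. If $m$ vanishes to order $10-k$ at the pure points and, for $k=6$, vanishes at the lopsided points, then $m$ is controlled.
\item[iii)] Let $k=8,10$. If $m$ vanishes to order $11-k$ at the pure points, then $m$ is negligible.
\item[iv)] Let $k=6$. If $m$ is even, vanishes on the diagonal and at the lopsided points, and vanishes to order 5 at the pure points, then $m-\im\Omega n$ is negligible for some $n$ which vanishes near the sonic points.
\end{itemize}
The first claim of i), and ii), also hold in finite regularity, with a loss of 3 and 4 derivatives respectively.
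\end{lemma}

Both lemmas are proved in Appendix \ref{appA}.

\subsection{Approximate conservation laws}

\begin{lemma}\label{law}
For every smooth real even function $m$ on $\T$ there is an even functional $Q=Q_2+Q_4+Q_6$, with $Q_2$ plain and $Q_2(\theta,-\theta)=m(\theta)$, whose canonical density $\rho$ satisfies
\begin{equation}\label{cons}
\dot\rho=\nabla F+E\ .
\end{equation}
Here $\bar F$ is even, and $E$ is controlled and has no plain quartic part. Moreover
\begin{equation}\label{F2}
\bar F_2=(c_1+c_2)\rho_2\ .
\end{equation}
\end{lemma}
\proof All the symbols of $\dot Q$ are odd, and there is no quadratic part. The part of degree $k$ is $\im\Omega Q_k$ plus terms determined by the $Q_l$ with $l<k$.

By Lemma \ref{div} i) we can choose $Q_4$ so that the quartic part is alternating and controlled. At a pure point, in centered coordinates, an odd symmetric symbol on $\Gamma_k$ is a multiple of $\sum\theta_i^3$ up to $O(|\theta|^5)$, and $\Omega=\mp\frac13\sum\theta_i^3+O(|\theta|^5)$. So we can choose $Q_6$, constant near these points, so that the sextic part vanishes there to order 5. By Lemma \ref{div} ii), the parts of degree 6, 8 and 10 are then controlled.

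Let $E$ be a controlled density of $\dot Q$ with no plain quartic part. Replacing it by its odd part, we may take it odd. Then $\dot\rho-E$ is odd and has zero sum, which gives \eqref{cons}. For $k=2$ one has $\Omega=2\tan(S/2)(c_1+c_2)$, which gives \eqref{F2}.\qed

\subsection{The interaction estimate}

\begin{lemma}\label{mono}
On a small ball of $\ell^2$ there is a $C^1$ function $\Ic$ such that
$$
|\Ic|\sleq\norma u^4\ ,\qquad|\di\Ic(u)f|\sleq\norma u^2\norma u_-\norma f_+\ ,\qquad\dot\Ic\ge\Dc\ .
$$
\end{lemma}

\begin{remark}
No such function exists if $W''''(0)>0$, since then there are breathers of arbitrarily small norm \cite{Jam03}.
\end{remark}

Let $(\rho^i,F^i,E^i)$, $i=1,2$, be given by Lemma \ref{law} with
$$
m_1(\theta):=\cos\theta\ ,\qquad m_2(\theta):=\tfrac12(1+\cos^2\theta)\ ,
$$
and put $I:=\frac12\sum_{i<j}(\rho^1_i\rho^2_j-\rho^2_i\rho^1_j)$. Summing the telescopic series and using Lemma \ref{bounds}, we get
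\begin{equation}\label{Idot}
\dot I=Z+O(\norma u^2\Dc)\ ,\qquad Z:=\sum_j\big(\bar F^1_j\rho^2_j-\bar F^2_j\rho^1_j\big)\ .
\end{equation}
The functional $Z$ is even and $Z_4$ is plain. We evaluate $Z_4$ at $(\theta,-\theta,\theta',-\theta')$ using \eqref{F2}, and write $c=\cos\theta$, $c'=\cos\theta'$. The pairings of $\theta$ with $\pm\theta'$ give zero, because the $\rho^i_2$ are even. The others give
$$
\tfrac13(c-c')\big[m_1(\theta)m_2(\theta')-m_2(\theta)m_1(\theta')\big]=\tfrac16(c-c')^2(1-cc')\ .
$$
At the same point the symbol of $\norma{B^1}^2$ is $\frac43(c-c')^2(1-cc')$. By Lemma \ref{div} i) there is an odd plain quartic functional $N$ such that
\begin{equation}\label{Y}
Y:=8(Z-\dot N)\qquad\text{satisfies}\qquad Y_4=\norma{B^1}^2\ .
\end{equation}

To describe the rest of $Y$ we need two notions. The \emph{mean} of a plain density on a wave $u_j=w(\alpha+j\theta)$ is its average over $\alpha\in\T$. It depends only on the corresponding functional. For a sextic density and $w=A\cos$, it is $\frac5{16}A^6$ times the value of the symbol on the diagonal.

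The \emph{long wave expansion} $\lw E$ of a density $E$ is the formal series obtained from its plain part by replacing $u_{j+a}$ with $\sum_la^lv_l/l!$, where $v_0=v$ and $v_{l+1}=\partial v_l$. It encodes the Taylor series of the plain symbols at 0. We give $v_l$ the weight $l+1$, write $O_d$ for terms of weight at least $d$, and write $\equiv$ for equality modulo total derivatives. The expansion of a functional is defined modulo total derivatives. It is $\equiv O_d$ exactly when, for every $k$, the symbol on $\Gamma_k$ vanishes to order $d-k$ at 0.

\begin{lemma}\label{symb}
The even functional $Y$ has the following properties.
\begin{itemize}
\item[i)] The mean of $Y_6$ on $A\cos(\alpha+j\theta)$ is $\frac14A^6\sin^4\theta$.
\item[ii)] $Y_6$ vanishes at the lopsided points.
\item[iii)] Modulo total derivatives and $O_{11}$, the expansions of both $Y(u)$ and $Y(\sigma u)$ are
\begin{equation}\label{sos}
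\Big(v_1v_2-vv_3+\frac{21}4v^3v_1\Big)^2+\frac12v^4v_2^2+\frac32v^2v_1^4+\frac{167}{16}v^6v_1^2+v^{10}\ .
\end{equation}
\end{itemize}
\end{lemma}
The proof is in Appendix \ref{appB}.

\vskip5pt\noindent{\it Proof of Lemma \ref{mono}.}
We first compare $Y$ with a positive functional. Let
$$
P(u):=\frac1{32}\sum_j\big[a_j^2(\delta^2u)_j^2+3a_j(\delta u)_j^4\big]\ .
$$
Its mean on $\cos(\alpha+j\theta)$ is $\frac14\kappa(\theta)\sin^4\theta$, where $\kappa:=2\med{a_0^2\cos^2\alpha+3a_0\sin^4\alpha}$. The function $\kappa$ is smooth, positive, even and $\pi$-periodic, and $\kappa(0)=1$. Let $\tilde u$ be obtained from $u$ by the multiplier $\kappa^{-1/6}$, and put
$$
Y^*:=P(\tilde u)+\sum_j\Big[\Big(B^1_j+\frac{21}{16}(u_{j+1}^4-u_j^4)\Big)^2+\frac{167}{64}u_j^6(\delta u)_j^2+u_j^{10}\Big]\ .
$$
This functional is plain, even and invariant under $u\mapsto\sigma u$, and $Y^*_4=Y_4$. Since $B^1$ vanishes on $\cos(\alpha+j\theta)$ and $\lw{B^1}=v_1v_2-vv_3+O_6$, it has the three properties of Lemma \ref{symb}.

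So Lemma \ref{div} iii), iv) apply to $Y-Y^*$. They give a sextic functional $N'$, vanishing near the sonic points, such that $Y-Y^*-\im\Omega N'$ is negligible. The parts of $\dot N'$ of degree 8 and 10 vanish near the pure points, and are negligible too. Hence
\begin{equation}\label{first}
\frac{\di}{\di t}(8I-8N-N')=Y^*+O(\norma u\Dc)\ .
\end{equation}
Moreover
\begin{equation}\label{coerc}
\Sc(u)\sleq\Sc(\tilde u)\sleq Y^*\ ,\qquad\norma{B^1}^2\sleq Y^*+\Rc\ .
\end{equation}
For the last inequality we used that $\sum(u_{j+1}^4-u_j^4)^2$ is controlled, by Lemma \ref{div} ii).

It remains to pass from $B^1$ to all the $B^l$. The function
$$
\Phi(x):=\sum_{l\ge1}l^{-200}\,\frac{1-\cos lx}{1-\cos x}
$$
is of class $C^{196}$. Let $K:=1+\max\Phi$, and let $B^*$ be the form whose symbol is that of $B^1$ multiplied by $\sqrt{K-\Phi(\theta_1-\theta_2)}$. If a quadratic form has a symbol $\beta$ vanishing on $S=0$, then the symbol of its squared norm at $(\theta,-\theta,\theta',-\theta')$ is $\frac13(|\beta(\theta,\theta')|^2+|\beta(\theta,-\theta')|^2)$. Therefore the even functional $K\norma{B^1}^2-\Bc-\norma{B^*}^2$ vanishes at these points. It equals $\im\Omega N''$, with $N''$ odd and of class $C^{193}$.

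Being odd and symmetric, $N''$ vanishes at the sonic points, and to order 3 at the pure points. The symbols of $X$ vanish at the sonic points. So the parts of $\dot N''$ of degree at least 6 satisfy the assumptions of Lemma \ref{div} ii), and by Lemma \ref{bounds} they are $O(\Rc)$. For small $\norma u$, \eqref{coerc} and Young's inequality give
$$
-\dot N''\ge\Bc-K\norma{B^1}^2-C\Rc\ge\tfrac12\Bc-C'Y^*\ .
$$
By \eqref{first} and \eqref{coerc}, a large multiple $\Ic$ of $(C'+1)(8I-8N-N')-N''$ satisfies $\dot\Ic\ge\Dc$ on a small ball. The other two estimates hold because each density $E$ of degree $k$ involved satisfies
\begin{equation}\label{grad}
\norma E_1\sleq\norma u^k\ ,\qquad\norma{\di E(u)f}_1\sleq\norma u^{k-2}\norma u_-\norma f_+\ ,
\end{equation}
by the decay of its kernel.\qed

\subsection{Local decay}

\noindent{\it Proof of Theorem \ref{absorb}.}
Extend $\eta$ to $\Z$ by $p_{1-n}=p_n$ and $r_{-n}=-r_n$, $r_0=0$, and pass to the variables $u$. Then $\dot u=X(u)+\mathbf f$, with $\norma{\mathbf f}_+\sleq|\tau|+\norma f_+$. Integrating $\frac{\di}{\di t}\Ic$ we get
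\begin{equation}\label{intD}
\int_0^T\Dc\,\di t\sleq M^2+M\int_0^T\big(\tau^2+\norma u_-^2+\norma f_+^2\big)\di t\ ,
\end{equation}
which contains \eqref{ten}.

The density $u_ju_{j+1}$ has the same sum as $\rho^1_2$. So $\varrho_j:=u_ju_{j+1}+(\rho^1_4+\rho^1_6)_j$ also satisfies a law \eqref{cons}, with $E=E^1$ and a modified flux $F$. Put $w_0:=\lambda\tau$, $w_j:=u_j$ for $j\ge1$, and
$$
\psi_j:=\int_0^1z^j(1-z)^8\di z\ ,\qquad\Psi_j:=\sum_{i=0}^j\psi_i\ ,\qquad V:=\Psi_0w_0w_1+\sum_{j\ge1}\Psi_j\varrho_j\ .
$$
Since $\psi_j$ is comparable with $(1+j)^{-9}$, the sequence $\Psi$ is bounded and $|V|\sleq m(t)$.

The quadratic part of $V$ is $\sum_{j\ge0}\Psi_jw_jw_{j+1}$. Up to $f$, the linear part of the equation is $\dot w_j=w_{j+1}-w_{j-1}$, $j\ge1$. With $K_j:=w_j^2+w_{j-1}w_{j+1}$, it gives
$$
(w_jw_{j+1})^{\displaystyle\cdot}=K_{j+1}-K_j\quad(j\ge1)\ ,\qquad(w_0w_1)^{\displaystyle\cdot}=K_1-w_1^2-w_0^2+\dot w_0w_1\ .
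$$
In the terms of higher degree we use \eqref{cons} and sum by parts. The flux contributes $O(\sum(1+|j|)^{-9}u_j^4)$, which is $O(\norma u_-^{3/2}\Dc^{1/4})$ by H\"older's inequality. The action of $\mathbf f$ on $\rho^1_4+\rho^1_6$ is estimated by \eqref{grad}. With $L:=|\tau|+\norma u_-$ we obtain
\begin{equation}\label{vir}
-\frac{\di V}{\di t}\ge\psi_0w_0^2+\sum_{j\ge1}\psi_jK_j-C\Big[L\big(|\dot\tau|+\norma f_+\big)+ML^2+L^{3/2}\Dc^{1/4}+\Dc\Big]\ .
\end{equation}
For $0<z<1$ put $y_j:=z^{j/2}w_j$. Then
$$
w_0^2+\sum_{j\ge1}z^jK_j=\frac12\Big[y_0^2+y_1^2+\sum_{j\ge1}(y_{j-1}+y_{j+1})^2\Big]\ .
$$
Each $y_i$ is a signed sum of at most $i+1$ of the quantities squared in the bracket. So the bracket is at least $y_i^2/(i+1)$ for every $i$, and hence at least a constant times $\sum_i(1+i)^{-3}z^iw_i^2$. Integrating against $(1-z)^8\di z$, we find that the first two terms on the right of \eqref{vir} add up to at least $L^2/C$. Therefore, for small $M$,
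$$
\int_0^TL^2\di t\sleq m(0)+m(T)+\int_0^T\big(\Dc+\dot\tau^2+\norma f_+^2\big)\di t\ .
$$
Inserting \eqref{intD} and taking $\mu_0$ small gives \eqref{loc}.\qed

\subsection{Nonlinear estimates close to the breathers}

\noindent{\it Proof of Theorem \ref{main}.}
Item i) is Remark \ref{exist}. Since $(p,r)(t)\mapsto(p,-r)(-t)$ is a symmetry, the estimates below also hold backward in time, and we consider $t\ge0$. We use the coordinates of Theorem \ref{coord} and put $\omega_0:=\omega(0)$, $m:=\norma\eta^2+\tau^2$.

Let $[0,T]$ be an interval on which the coordinates are defined and $M:=\sup m\le\mu_0^2$. There $H-p_0^2/2$ is bounded, so conservation of energy gives $|p_0(t)-\bar p|+|\omega(t)-\bar p|\sleq1/\bar p$. By \eqref{eta}, the right half of $\eta$ solves \eqref{half}, and so does the left half in the variables $(-\tilde p_{-n},\tilde r_{-n-1})_{n\ge1}$. By Theorem \ref{coord}, $|\dot\tau|+\norma f_+\sleq\omega_0^{-1}\norma\eta_-$. So, for $\omega_*$ large, \eqref{loc} gives
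\begin{equation}\label{A}
\int_0^T\big(\tau^2+\norma\eta_-^2\big)\di t\sleq m(0)+m(T)+M^2\sleq M\ .
\end{equation}
Let $\Ec:=H_0(\eta)+\omega_0^{-2}U(\varphi)$. In $\dot\Ec$ the terms $\pm\tau(\tilde p_1-\tilde p_{-1})$ cancel, and the rest is $O(\omega_0^{-1}(\tau^2+\norma\eta_-^2))$. Thus
\begin{equation}\label{E}
|\Ec(t)-\Ec(0)|\sleq\omega_0^{-1}M\ ,\qquad0\le t\le T\ .
\end{equation}
As $H_0(\eta)$ is comparable with $\norma\eta^2$, it follows that $M\sleq\norma{\eta(0)}^2+\omega_0^{-2}$. If $\mu_*$ is small and $\omega_*$ is large, this is less than $\mu_0^2/2$. By continuity all the estimates hold for every $T$, and ii.1) follows.

By \eqref{A} and \eqref{ten}, $\tau$ and $\norma\eta_-$ belong to $L^2(\R_+)$, and $\norma\eta_{10}$ belongs to $L^{10}(\R_+)$. These functions are Lipschitz, so they tend to zero. By interpolation $\norma\eta_s\to0$ for all $s>2$. Since $U'(\varphi)\to0$, the angle $\varphi$ converges to a critical point $\varphi_+$, and eventually $|\varphi-\varphi_+|\sleq\omega_0^2|\tau|$. This proves ii.2).

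Let $h_*(\omega)$ be the energy of $\gamma(\varphi_*,\omega)$. By Theorem \ref{coord} i), $h_*'(\omega)=\omega+O(1)$ and
\begin{equation}\label{om}
H=h_*(\omega)+H_0(\eta)+O\big(\norma\eta_-+|\varphi-\varphi_*|\big)\ .
\end{equation}
Since $\dot\Ec$ is integrable, $H_0(\eta)$ converges. By \eqref{om} with $\varphi_*=\varphi_+$, so does $\omega(t)$. This proves ii.3).

For iii) put $G:=\omega_0^{-2}|U(\varphi)-U(\varphi_*)|$. In a fixed neighborhood of $\varphi_*$, $G$ is comparable with $\omega_0^{-2}|\varphi-\varphi_*|^2$, and $\tau^2\sleq\omega_0^{-2}G$.

Let $\varphi_*$ be a minimum. As long as $\varphi$ stays in this neighborhood, $\Ec$ differs by a constant from $H_0+G$, and $m\sleq H_0+G$. By \eqref{E}, $\sup(H_0+G)\le2(H_0+G)|_{t=0}\sleq\mu^2$. So for small $\mu$ the angle $\varphi$ never leaves the neighborhood, $\norma\eta\sleq\mu$ and $|\varphi-\varphi_*|\sleq\omega_0\mu$. By \eqref{om}, $|\omega(t)-\omega_0|\sleq\mu$. This proves stability.

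Let $\varphi_*$ be a maximum. Take $\eta(0)=0$ and $\varphi(0)\ne\varphi_*$ arbitrarily close to $\varphi_*$, and suppose that $\varphi$ stays in the neighborhood for all $t\ge0$. Then $G(t)\to0$, and $0<\hat G:=\sup G\sleq\omega_0^{-2}$. Now \eqref{E} gives $H_0(\eta(t))\le G(t)+C\omega_0^{-1}M$. Hence $M\sleq\hat G$ and $m(0)+\limsup m(t)\sleq\omega_0^{-1}\hat G$. Since $|\dot G|\sleq|\tau|\norma\eta_-$, the first inequality of \eqref{A} yields
$$
\hat G\le\int_0^\infty|\dot G|\,\di t\sleq\omega_0^{-1}\hat G\ ,
$$
which is false for $\omega_*$ large. So $\varphi$ leaves the neighborhood.\qed

\appendix
\section{Technical lemmas on symbols}\label{appA}

\noindent{\it Proof of Lemma \ref{bounds}.}
Expand the coefficients in Fourier series. Each term is a product of factors shifted by at most some $L\ge1$. A block $c_1-c_2$ gives a translate of $\pm\frac12B^l$ with $0\le l\le2L$, whose $\ell^2$ norm is $O(L^{100}\sqrt\Bc)$. The other blocks give shifted products of the types
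$$
u\,\delta u\,\delta u\ ,\qquad u\,u\,\delta^2u\ ,\qquad u\,u\,u\,\delta u\ ,\qquad u\,u\,u\,u\,u\ .
$$
We claim that their $\ell^2$ norms are $O(L^2\sqrt\Sc)$. Indeed $(\delta u)_j^2\sleq a_j$, so $\sum(\delta u)_j^6\sleq\Sc$, and
$$
|u_{j+i}|\sleq\sqrt{a_j}+\sum_{|l|\le|i|}|(\delta u)_{j+l}|\ .
$$
With H\"older's inequality this proves the claim for the first two types. The fourth is immediate, and the third reduces to the others by $|x^3y|\le|x|^5+|x|y^2$.

The claim implies the statement on multipliers. The bounds by $\Dc$ and $\norma u\Dc$ follow from the Cauchy--Schwarz inequality, estimating unoccupied factors in $\ell^\infty$.

For the bound by $\Rc$, a generator with at most one block $c_1-c_2$ contributes $O(L^{102}\Rc)$. If there are two such blocks, there are two unoccupied factors, and we attach one to each block. We have $B^0=0$ and
$$
B_j^{l+2}-2B_j^l+B_j^{l-2}=\check u_j(\delta^2u)_{j+l}-u_j(\delta^2\check u)_{j+l}\ .
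$$
So $B^l$ is a combination of $B^1,B^2,B^3$ and of products $u\,\delta^2u$, with coefficients of total size $O(l^2)$. By the claim, $B^l$ times a factor $u$ has norm $O(L^4(\norma u\sqrt\Bc+\sqrt\Sc))$. In all cases $C^{150}$ regularity makes the series converge.\qed

\vskip10pt
We will use the theorem of Schwarz \cite{Sch75}: if a compact group acts orthogonally on $\R^d$, then every smooth invariant function is a smooth function of a set of generators of the algebra of invariant polynomials. We write $P_l:=\sum\theta_i^l$.

\vskip5pt\noindent{\it Proof of Lemma \ref{div}.}
By a partition of unity it is enough to argue near each point of $\Gamma_k$. Symmetry, reality and parity of $n$ are restored by averaging. Near a point where an allowed generator does not vanish there is nothing to prove. The same is true where $\Omega\ne0$, in cases i) and iv). Adding $\pi$ to all the variables changes the generators and $\Omega$ at most by a sign, so of two points related in this way we treat only one.

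\vskip5pt\noindent{\it Degree four.} On $S=0$ one has
$$
\Omega=8\sin\frac{\theta_1+\theta_2}2\sin\frac{\theta_1+\theta_3}2\sin\frac{\theta_2+\theta_3}2\ ,
$$
and the three sums are local coordinates. This gives the first claim. An odd symmetric $m$ vanishes at $(\theta,-\theta,\theta',-\theta')$ because the opposite of this point is a permutation of it.

On $S=\pi$, some generator $(c_1-c_2)(c_3-c_4)$ is nonzero unless three of the $c_i$ agree. In that case the point is a permutation of $(\theta,\theta,-\theta,\pi-\theta)$ or of $(\theta,\theta,\theta,\pi-3\theta)$. There $\Omega$ equals $4\sin\theta$, respectively $4\sin\theta\,(3-2\sin^2\theta)$. So only $(0,0,0,\pi)$ remains.

Near it we use the coordinates $\theta_1,\theta_2,\theta_3$ and their power sums. By Schwarz's theorem an odd symmetric function belongs to the ideal $(P_1,P_3)$. In particular $\Omega=P_1A+P_3A'$, with $A(0)=4$. Hence the same ideal is generated by $\Omega$ and
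$$
3P_3-P_1P_2=\sum_{i<j\le3}(\theta_i-\theta_j)(\theta_i^2-\theta_j^2)\ .
$$
This function is controlled, because $\theta_i^2-\theta_j^2$ is a smooth multiple of $c_i-c_j$, and $c_l-c_4\ne0$ for $l\le3$.

\vskip5pt\noindent{\it Degree $k\ge6$, the $c_i$ are not all equal.} Say $c_1\ne c_2$. For $k\ge8$ the generator $(c_1-c_2)\cdot1$ is slack and nonzero. For $k=6$ some slack generator $(c_1-c_2)(c_3-c_4)$ is nonzero, unless five of the $c_i$ agree, say $c_2=\dots=c_6$. If then $s_3\ne0$, we use the slack generator $(c_1-c_2)s_3^2$.

Otherwise the point is lopsided, and $s_2,\dots,s_6$ are local coordinates. In case ii), $m$ is a combination of these $s_i$. In case iv), being even, it is a combination of their products $s_is_j$. Each term can be multiplied and divided by $c_1-c_l$, with $l\ne1,i,j$. This gives generators, which are slack in case iv).

\vskip5pt\noindent{\it The $c_i$ are equal and the $s_i$ are nonzero.} The generator $s_1^2s_4^2$ is nonzero, and it is slack for $k\ge8$. In case iv), either $\Omega\ne0$ or the point lies on the diagonal. Near such a point the diagonal is a smooth curve in $\Gamma_6$, cut out transversally by the differences $c_i-c_j$. So $m$ is a combination of these, and hence of the slack generators $(c_i-c_j)s_l^2$.

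\vskip5pt\noindent{\it The pure point $0$.} Here $s_i/\theta_i$ is smooth and nonzero. Using $\theta_i=-\sum_{j\ne i}\theta_j$, every monomial of degree at most 4 is a combination of monomials with all exponents at most 2. Then ii) and iii) follow from Taylor's formula. For ii) one uses blocks occupying $3+3$, $3+5$ and $5+5$ variables, and for iii) blocks occupying $3+4$ and $4+5$ variables.

For iv) put $x_i:=\theta_i^2$, and let $\sim$ denote equality modulo the ideal of negligible germs. We have
\begin{equation}\label{move}
\theta_a\theta_b\,x_i\sim\theta_a\theta_b\,x_j\qquad\text{if }i,j\notin\{a,b\}\ .
\end{equation}
Thus all products $x_ix_j$ with $i\ne j$ are equivalent; let $x_*$ be one of them. For $a,b\ne i$, \eqref{move} gives $\theta_a\theta_bx_i^2\sim\theta_a\theta_bx_*$. Summing over such $a,b$ we get $x_i^3\sim x_ix_*$. It follows that all monomials of degree three in $x$ are equivalent. Since $P_1=0$,
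$$
P_3^2=\sum_{i,j}\theta_i\theta_jx_ix_j\sim x_*P_1^2=0\ ,\qquad x_jP_5=\sum_i\theta_ix_i^2x_j\sim x_1^3P_1=0\ .
$$
So $P_3^2$, $P_3P_5$ and $P_5^2$ are negligible. Together with $P_2,P_4,P_6$ they generate the even symmetric polynomials on $\{P_1=0\}$.

By Schwarz's theorem, $m=G(x)+m'$, where $G$ is a smooth symmetric function of $x\in\R^6$ and $m'$ is a combination of $P_3^2,P_3P_5,P_5^2$. Thus $m'$ is negligible, is $O(|\theta|^6)$, and vanishes on the diagonal. The polynomials $1,P_2,P_2^2,P_4$ are linearly independent on $\{P_1=0\}$, so the assumptions give $G=O(|x|^3)$ and $G(t,\dots,t)=0$ for $t\ge0$. Hence, for $x_1\ge0$,
$$
G(x)=G(x)-G(x_1,\dots,x_1)=\sum_{i,j,l}(x_i-x_1)x_jx_l\,G_{ijl}(x)
$$
with smooth $G_{ijl}$, and this is negligible.\qed

\section{Computation of the interaction term}\label{appB}

\noindent{\it Proof of Lemma \ref{symb} i).}
The alternating parts of $\rho^i$ and $F^i$ have degree at least 4, and $N$ is plain. So the plain part of $Y$, up to degree 6, involves only the plain parts of $\rho^i$, $F^i$ and $X$, and in this proof we discard the others. By continuity we may take $\theta/\pi$ irrational.

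Since $3\sin\theta\ne\sin3\theta$, there are a constant $\beta$ and $\Lambda=2\sin\theta+O(A^2)$ such that the wave
$$
u_j=A\cos(\alpha+j\theta)+\beta A^3\cos3(\alpha+j\theta)
$$
satisfies $X(u)=\Lambda\partial_\alpha u+O(A^5)$. On this wave $B^1=O(A^4)$, so the means of $Y_4$ and of $\dot N$ are $O(A^8)$.

By \eqref{cons}, $\Lambda\partial_\alpha\rho^i=\nabla F^i+O(A^6)$. So, for $l\ne0$, the $l$-th Fourier coefficient in $\alpha$ of $\bar F^i$ is that of $\rho^i$ multiplied by $\frac12l\Lambda\cot(l\theta/2)$, up to $O(A^6)$. This factor is even in $l$ and independent of $i$. Therefore the nonzero harmonics cancel in the mean of $Z$, and
\begin{align}
\tfrac18\med{Y_6}&=\med{\bar F^1}\med{\rho^2}-\med{\bar F^2}\med{\rho^1}+O(A^8)\nonumber\\
&=\tfrac3{16}A^6\big[(\bar F^1_4-2c\rho^1_4)m_2-(\bar F^2_4-2c\rho^2_4)m_1\big]+O(A^8)\ .\label{det}
\end{align}
Here $c=\cos\theta$, we used \eqref{F2}, and the quartic symbols are evaluated at $(\theta,\theta,-\theta,-\theta)$.

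Near $S=0$ the plain quartic part of \eqref{cons} reads
$$
2\tan(S/2)\bar F_4=\Omega\rho_4+\frac12\sum_{l=1}^4m(\theta_l-S/2)\,\nu\big((\theta_i)_{i\ne l}\big)\ .
$$
We evaluate it at $(\theta+\epsilon,\theta+\epsilon,-\theta+\epsilon,-\theta+\epsilon)$. With $n(\epsilon):=\nu(\theta+\epsilon,\theta+\epsilon,-\theta+\epsilon)$, the last term is $m(\theta+\epsilon)n(\epsilon)-m(\theta-\epsilon)n(-\epsilon)$. At first order in $\epsilon$ we get
$$
\bar F_4-2c\rho_4=\tfrac12\big(m'(\theta)n(0)+m(\theta)n'(0)\big)\ .
$$
By \eqref{nu}, $n(0)=-\frac23\sin\theta$. Moreover $m_1'm_2-m_2'm_1=-\frac12\sin^3\theta$. So the bracket in \eqref{det} equals $\frac16\sin^4\theta$, which gives the claim.\qed

\vskip10pt
For the other two items, note that $X(\sigma u)=-\sigma X(u)$. Hence the pairs $(-\rho^1(\sigma u),F^1(\sigma u))$ and $(\rho^2(\sigma u),-F^2(\sigma u))$ also satisfy Lemma \ref{law}, with the same $m_1,m_2$, and they produce $Y(\sigma u)$ in place of $Y(u)$. This operation adds $\pi$ to all the arguments of the symbols. So it is enough to study $Y$ at $(0,0,0,0,0,\pi)$ and at $0$. We put
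$$
\rho:=\rho^1,\quad F:=F^1,\quad h:=\rho^2-\rho^1,\quad G:=F^2-F^1,
$$
so that $Z=\sum_j(\bar F_jh_j-\bar G_j\rho_j)$. Since $m_2-m_1=\frac12(1-\cos\theta)^2=\theta^4/8+O(\theta^6)$, the symbols $h_2$ and $\bar G_2$ vanish to order 4 at 0.

\vskip5pt\noindent{\it Proof of Lemma \ref{symb} ii).}
Consider the alternating quartic part of the law \eqref{cons} for $h$, near $\theta^*:=(0,0,0,\pi)$. The controlled term vanishes to order 2 at $\theta^*$. So does the term in which the alternating part of $X$ acts on $h_2$: either all the arguments of $X$ are near 0, or both arguments of $h_2$ are. Thus
$$
2\tan\big((S-\pi)/2\big)\bar G_4=\Omega h_4+O(|\theta-\theta^*|^2)\ .
$$
The differentials of $S$ and $\Omega$ are independent at $\theta^*$, so the alternating symbols satisfy
\begin{equation}\label{van}
h_4(\theta^*)=\bar G_4(\theta^*)=0\ .
\end{equation}

The value of $Z_6$ at $(0,0,0,0,0,\pi)$ is a sum of products of a plain quadratic symbol and an alternating quartic symbol. If $\pi$ is an argument of the quadratic one, the factor coming from $h$ or $\rho$ vanishes because of the cutoff $\chi$. Otherwise the factor coming from $h$ or $\bar G$ is evaluated at $(0,0)$ or at $\theta^*$, and it vanishes. Finally $\dot N$ vanishes at the sonic points, because $N$ does.\qed

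\vskip10pt\noindent{\it Proof of Lemma \ref{symb} iii).}
Let $\partial_t$ and $\partial_*$ be the derivations commuting with $\partial$ such that
$$
\partial_tv=\lw X=2v_1+\tfrac13\partial_*v+O_6\ ,\qquad\partial_*v=v_3-6v^2v_1\ .
$$
For a density $E$, the difference $\lw{\dot E}-\partial_t\lw E$ comes from the alternating part of $X$, which has weight at least 6, acting on the alternating part of $E$. It is $O_9$ for $E=\rho$ and, by \eqref{van}, $O_{10}$ for $E=h$. Each block has weight at least 5, so controlled densities have weight at least 10.

Let $\Theta:=\frac\partial2\coth\frac\partial2=1+O(\partial^2)$, and define $F',G'$ by
$$
\lw{\bar F}=\Theta(F'+2\lw\rho)\ ,\qquad\lw{\bar G}=\Theta(G'+2\lw h)\ .
$$
Then \eqref{cons} becomes
\begin{equation}\label{lwc}
(\partial_t-2\partial)\lw\rho=\partial F'+O_9\ ,\qquad(\partial_t-2\partial)\lw h=\partial G'+O_{10}\ .
\end{equation}
The alternating symbols of $\rho$ and $h$ vanish near 0, and $\Theta$ is symmetric modulo total derivatives. Hence
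\begin{equation}\label{lwZ}
\lw Z\equiv(\Theta F')\lw h-(\Theta G')\lw\rho\ .
\end{equation}

We use two conservation laws of the modified KdV equation, which are checked by differentiation: $\partial_*v^2=\partial\mathsf j$ and $\partial_*\mathsf h=\partial\mathsf k$, where
\begin{align*}
\mathsf j&=2vv_2-v_1^2-3v^4\ ,\qquad\mathsf h=v_2^2+10v^2v_1^2+2v^6\ ,\\
\mathsf k&=2v_2v_4-v_3^2+20v^2v_1v_3-16v^2v_2^2-20vv_1^2v_2-v_1^4\\
&\qquad+12v^5v_2-90v^4v_1^2-9v^8\ .
\end{align*}
We also use the following fact. If a differential polynomial $E$ has only terms of degree at least 4 and $\partial_*E\equiv0$, then $E\equiv0$. Indeed, the symbol of lowest degree, multiplied by $P_3$, must vanish on $\{P_1=0\}$, and one concludes by induction on the degree.

The series $\lw\rho$ and $\lw h$ contain only even weights. We have $\lw\rho=v^2+O_4$, and so $3F'=\mathsf j+O_5$. The only possible term of $\lw h$ of weight less than 6 is a multiple of $v^4$, and it vanishes by the weight 7 part of \eqref{lwc}. By the weight 9 part, the terms of weight 6 form a conserved density for $\partial_*$, whose quadratic part is $\equiv v_2^2/8$. Hence, for some $y$ of weight 5,
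$$
8\lw h=\mathsf h+\partial y+O_8\ ,\qquad24G'=\mathsf k+\partial_*y+O_9\ .
$$
Inserting in \eqref{lwZ} we get
$$
24\lw Z\equiv\mathsf j\mathsf h-\mathsf kv^2-\partial_*(v^2y)+O_{11}\ .
$$
Modulo total derivatives, every polynomial of weight 7 with terms of degree 4 and 6 is a multiple of $vv_1^3$. This applies to $v^2y$. Since $N$ is odd, $\lw N$ is also a multiple of $vv_1^3$, modulo total derivatives and $O_9$. So, for some constant $\beta$,
$$
3\lw Y\equiv\mathsf j\mathsf h-\mathsf kv^2+\beta\,\partial_*(vv_1^3)+O_{11}\ .
$$
Put $\mathsf b:=v_1v_2-vv_3$. Integration by parts gives
\begin{align*}
\mathsf j\mathsf h-\mathsf kv^2&\equiv3v^2v_3^2-3v_1^2v_2^2+33v^4v_2^2-129v^2v_1^4+114v^6v_1^2+3v^{10}\ ,\\
\partial_*(vv_1^3)&\equiv9v_1^2v_2^2+3vv_2^3-24v^2v_1^4\ ,\\
\mathsf b^2&\equiv v^2v_3^2+2v_1^2v_2^2+vv_2^3\ ,\\
\mathsf b\,v^3v_1&\equiv v^4v_2^2-5v^2v_1^4\ .
\end{align*}
By \eqref{Y} the quartic part of $\lw Y$ is $\equiv\mathsf b^2+O_{11}$. The quartic part of $\partial_*(vv_1^3)$ has a symbol proportional to $P_3^2$, so it is not a total derivative. This forces $\beta=1$, and
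\begin{equation}\label{last}
\lw Y\equiv\mathsf b^2+11v^4v_2^2-51v^2v_1^4+38v^6v_1^2+v^{10}+O_{11}\ .
\end{equation}
Completing the square by means of the formula for $\mathsf b\,v^3v_1$ gives \eqref{sos}.\qed

\begin{remark}
On $v=\cos\theta x$ the sextic part of \eqref{last} has mean $(55-51)\theta^4/16=\theta^4/4$, in agreement with the independent computation in item i).
\end{remark}

\begin{thebibliography}{KMM17}

\bibitem[Bam96]{Bam96} D. Bambusi, \emph{Exponential stability of breathers in Hamiltonian networks of weakly coupled oscillators}, Nonlinearity \textbf{9} (1996), 433--457.

\bibitem[Bam13]{Bam13} D. Bambusi, \emph{Asymptotic stability of breathers in some Hamiltonian networks of weakly coupled oscillators}, Comm. Math. Phys. \textbf{324} (2013), 515--547.

\bibitem[BG93]{BG93} D. Bambusi and A. Giorgilli, \emph{Exponential stability of states close to resonance in infinite-dimensional Hamiltonian systems}, J. Stat. Phys. \textbf{71} (1993), 569--606.

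\bibitem[CEW17]{CEW17} N. Cuneo, J.-P. Eckmann and C. E. Wayne, \emph{Energy dissipation in Hamiltonian chains of rotators}, arXiv:1702.06464.

\bibitem[CGT09]{CGT09} J. Colliander, M. Grillakis and N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. \textbf{62} (2009), 920--968.

\bibitem[CT09]{CT09} S. Cuccagna and M. Tarulli, \emph{On asymptotic stability of standing waves of discrete Schr\"odinger equation in $\Z$}, SIAM J. Math. Anal. \textbf{41} (2009), 861--885.

\bibitem[FMF03]{FMF03} S. Flach, A. E. Miroshnichenko and M. V. Fistul, \emph{Wave scattering by discrete breathers}, Chaos \textbf{13} (2003), 596--609.

\bibitem[FW98]{FW98} S. Flach and C. R. Willis, \emph{Discrete breathers}, Phys. Rep. \textbf{295} (1998), 181--264.

\bibitem[IT23]{IT23} M. Ifrim and D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi \textbf{11} (2023), arXiv:2205.12212.

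\bibitem[IT24]{IT24} M. Ifrim and D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations}, arXiv:2410.10052.

\bibitem[Jam03]{Jam03} G. James, \emph{Centre manifold reduction for quasilinear discrete systems}, J. Nonlinear Sci. \textbf{13} (2003), 27--63.

\bibitem[KMM17]{KMM17} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Nonexistence of small, odd breathers for a class of nonlinear wave equations}, Lett. Math. Phys. \textbf{107} (2017), 921--931.

\bibitem[KPS09]{KPS09} P. G. Kevrekidis, D. E. Pelinovsky and A. Stefanov, \emph{Asymptotic stability of small bound states in the discrete nonlinear Schr\"odinger equation}, SIAM J. Math. Anal. \textbf{41} (2009), 2010--2030.

\bibitem[MA94]{MA94} R. S. MacKay and S. Aubry, \emph{Proof of existence of breathers for time-reversible or Hamiltonian networks of weakly coupled oscillators}, Nonlinearity \textbf{7} (1994), 1623--1643.

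\bibitem[Miz09]{Miz09} T. Mizumachi, \emph{Asymptotic stability of lattice solitons in the energy space}, Comm. Math. Phys. \textbf{288} (2009), 125--144.

\bibitem[MP12]{MP12} T. Mizumachi and D. Pelinovsky, \emph{On the asymptotic stability of localized modes in the discrete nonlinear Schr\"odinger equation}, Discrete Contin. Dyn. Syst. Ser. S \textbf{5} (2012), 971--987.

\bibitem[MY21]{MY21} M. Maeda and M. Yoneda, \emph{Asymptotic stability of soliton for discrete nonlinear Schr\"odinger equation on one-dimensional lattice}, arXiv:2112.00998.

\bibitem[PV09]{PV09} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 261--290.

\bibitem[Sch75]{Sch75} G. W. Schwarz, \emph{Smooth functions invariant under the action of a compact Lie group}, Topology \textbf{14} (1975), 63--68.

\bibitem[Tao07]{Tao07} T. Tao, \emph{Two remarks on the generalised Korteweg--de Vries equation}, Discrete Contin. Dyn. Syst. \textbf{18} (2007), 1--14.

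\bibitem[TP96]{TP96} S. Takeno and M. Peyrard, \emph{Nonlinear modes in coupled rotator models}, Phys. D \textbf{92} (1996), 140--163.

\end{thebibliography}
\end{document}
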